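\documentclass[a4paper,12pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\usepackage{titlesec}
\titleformat{\section}{\bfseries\scshape\Large}{\thesection}{1em}{}
\titleformat*{\subsection}{\scshape\bfseries\large}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Hf}{H_{\mathrm f}}
\newcommand{\Pf}{P_{\mathrm f}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ran}{Ran}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{hyp}{Hypothesis}

\title{\LARGE\scshape Absence of Eigenvalues and Absolute Continuity in the Renormalized Massless Translation-Invariant Nelson Model}
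\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the fiber operators of the infrared divergent Nelson model, with or without ultraviolet cutoff. Dam and Hinrichs showed that they have no ground state. We prove that they have no eigenvalues at all. This holds for every non-zero coupling, every total momentum and in every dimension, and it requires neither rotation invariance nor continuity of the dispersion relation.

For the physical model in three dimensions, we further prove that the joint energy-momentum spectrum is purely absolutely continuous at every non-zero coupling. Hence, almost every fiber operator has purely absolutely continuous spectrum. In every fiber, we obtain H\"older continuity of spectral measures at all energies and absolute continuity at low energies.

\bigskip\noindent
{\footnotesize\emph{Keywords:} Nelson Model, Infrared Problem, Embedded Eigenvalues, Absolutely Continuous Spectrum}
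\end{abstract}

\section{Introduction}

In this paper, we show that an infrared divergence removes the entire point spectrum of the fiber operators in the translation-invariant Nelson model. In the physical case, we show that it also removes the singular continuous spectrum for almost every total momentum. Neither statement restricts the size of the coupling or of the energy.

\bigskip\noindent
Let us describe the results informally; precise statements follow in Section~\ref{sec:model}. The Nelson model \cite{Nelson} couples a non-relativistic particle linearly to a scalar Bose field. At total momentum $\xi$ and with ultraviolet cutoff $\Lambda$, its Hamiltonian is
\[
H_\Lambda(\xi)=|\xi-\Pf|^2+d\Gamma(\omega)+\int_{|k|\le\Lambda}v(k)(a_k^\dagger+a_k)\,dk+E_\Lambda ,
\]
where $\Pf$ is the field momentum and the constant $E_\Lambda$ is chosen such that a limit $H_\infty(\xi)$ exists \cite{Nelson,Cannon,GW,DH}. The physical massless model is given by
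\begin{equation}\label{eq:physical}
\omega(k)=|k|,\qquad v(k)=g|k|^{-1/2},\qquad k\in\R^3,\quad g\in\R\setminus\{0\}.
\end{equation}
It is infrared divergent, that is, $v/\omega$ fails to be square-integrable near zero.

The study of the infrared problem in this model goes back to Fr\"ohlich \cite{Frohlich}. Building on work of Hasler and Herbst \cite{HH}, Dam \cite{Dam} proved for $\Lambda<\infty$ that $\inf\sigma(H_\Lambda(\xi))$ is never an eigenvalue. Dam and Hinrichs \cite[Theorem~2.7]{DH} proved the same for $\Lambda=\infty$, and their theorem is the closest predecessor of our results. Besides the infrared divergence, they assume that the dimension is at least two, that $\omega$ and $v$ are rotation invariant, that $\omega$ is continuous and strictly increasing in $|k|$, and that $|k|/\omega(k)$ has a limit in $(0,\infty)$ as $k\to0$. Ground states can be recovered in non-Fock representations; see \cite{HHS,FHV} for recent non-perturbative constructions.

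Much less is known above the bottom of the spectrum. At weak coupling, De Roeck, Fr\"ohlich and Pizzo \cite{DFP} exclude sufficiently regular embedded mass shells close to the free one in the Cherenkov regime. For non-relativistic QED at small coupling and small total momentum, Chen, Faupin, Fr\"ohlich and Sigal \cite{CFFS} prove a limiting absorption principle and deduce absolute continuity. Weak coupling results for a friction model and for massive bosons are given in \cite{DFS,DS}. For models without translation invariance, the absence of eigenvectors and of ground states due to infrared divergence is studied in \cite{AHH,DG}. We are not aware of an earlier result excluding embedded eigenvalues or singular continuous spectrum for \eqref{eq:physical} at arbitrary coupling.

Our first result, Theorem~\ref{thm:noev}, states that $H_\Lambda(\xi)$ has no eigenvalue whenever $v/(\omega+|k|)$ is not square-integrable near zero. This contains the theorem of Dam and Hinrichs, and it needs only the hypotheses under which they construct the renormalized operator. The proofs in \cite{HH,Dam,DH} analyze the resolvent in the pull-through formula, which is unavailable at an embedded eigenvalue. We instead project the eigenvalue equation onto states with exactly one boson below a given energy scale. This bounds the coupling at that scale in terms of the probabilities that the softest or the second softest boson is found there. These probabilities are summable over the scales. Iterating the same estimate gives H\"older continuity of spectral measures (Theorem~\ref{thm:holder}).

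Our second main result, Theorem~\ref{thm:ac}, concerns absolute continuity in three dimensions. It is known that infrared divergence leads to non-Fock asymptotic fields \cite{Frohlich,DG}, and the relation between long-range fields and the absence of sharp mass shells is the theme of \cite{Buchholz}. However, the usual construction of massless asymptotic fields needs an energy bound which keeps the particle slower than light \cite{FGS}. We avoid this restriction by using the positivity of the retarded fundamental solution of the wave equation. It makes the distribution of certain field operators monotone in time, regardless of how the particle moves. We combine this with an argument in the spirit of Kato's smoothness theory \cite{Kato}, applied to time averages of a two-boson counter.

We do not prove that \emph{every} fiber is purely absolutely continuous at \emph{all} energies. For \eqref{eq:physical}, our results leave open the possibility of singular continuous spectrum for a null set of total momenta. Such spectrum would have to lie a fixed distance above the bottom of the spectrum of the full Hamiltonian, and it could not charge any set of Hausdorff dimension zero.

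\section{Notation, Model and Main Results}\label{sec:model}

We fix Fock space notation in Section~\ref{sec:fock}. The model and the three theorems are presented in Section~\ref{sec:nelson}.

\subsection{Fock Space Operators}\label{sec:fock}

Let $\nu\in\N$ and $B_r=\{k\in\R^\nu:|k|\le r\}$, and let $\cF$ be the bosonic Fock space over $L^2(\R^\nu)$. Inner products are linear in the second argument. We write $(a_k\psi)^{(n)}=\sqrt{n+1}\,\psi^{(n+1)}(k,\cdot)$ for the pointwise annihilation operator. For $f\in L^2(\R^\nu)$, let $a(f)=\int\overline{f(k)}a_k\,dk$ and $a^\dagger(f)=a(f)^*$, and let $\ph(f)$ be the selfadjoint closure of $a(f)+a^\dagger(f)$. Given a dispersion relation $\omega$, the field energy and momentum are the second quantizations $\Hf=d\Gamma(\omega)$ and $\Pf=d\Gamma(k)$.

For measurable $S\subset\R^\nu$, we set
\[
N_S=d\Gamma(1_S),\qquad N=N_{\R^\nu},\qquad \Pi_S=1_{\{N_S=0\}}.
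\]
Then $\int_S\|a_k\psi\|^2dk=\|N_S^{1/2}\psi\|^2$, and $\Pi_S\to1$ strongly as the measure of $S$ tends to zero. If $\|e\|=1$, then $n(e)=a^\dagger(e)a(e)\le N$ counts the bosons in the mode $e$. We will use the standard bounds
\begin{equation}\label{eq:standard}
\begin{aligned}
\|\ph(f)\psi\|&\le 2\|\omega^{-1/2}f\|\,\|\Hf^{1/2}\psi\|+\|f\|\,\|\psi\|,\\
\|\ph(e)\psi\|&\le2\|(n(e)+1)^{1/2}\psi\|.
\end{aligned}
\end{equation}

\subsection{The Translation-Invariant Nelson Model}\label{sec:nelson}

Let $\omega:\R^\nu\to[0,\infty)$ and $v:\R^\nu\to\R$ be measurable. The following assumption combines Hypotheses~1 and~2 of \cite{DH} and is in force throughout the paper.

\begin{hyp}\label{hyp1}\leavevmode
\begin{enumerate}[(1)]
\item $\omega>0$ almost everywhere, and $v$ and $\omega^{-1/2}v$ are locally square-integrable.
\item $\omega$ and $v$ are even, and $\omega(k)/(1+|k|^2)$ is bounded.
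\item For some $\sigma>0$, we have $\inf_{|k|\ge\sigma}\omega(k)>0$ and
\[
\int_{|k|>\sigma}\Big(\frac{v(k)^2}{\omega(k)^{1/2}(1+|k|^2)}+\frac{v(k)^2\omega(k)}{(1+|k|^2)^2}\Big)dk<\infty .
\]
\end{enumerate}
\end{hyp}

\noindent
For $\Lambda\in[0,\infty)$, let $v_\Lambda=1_{B_\Lambda}v$ and $E_\Lambda=\int v_\Lambda^2/(\omega+|k|^2)\,dk$. We define
\begin{align*}
H_\Lambda&=-\Delta_x+\Hf+\ph(e^{-ik\cdot x}v_\Lambda)+E_\Lambda&&\text{on }L^2(\R^\nu,\cF),\\
H_\Lambda(\xi)&=|\xi-\Pf|^2+\Hf+\ph(v_\Lambda)+E_\Lambda&&\text{on }\cF .
\end{align*}
In contrast to \cite{DH}, we include the self-energy in these operators. By \eqref{eq:standard} and the Kato--Rellich theorem, they are selfadjoint on $\cD(H_0)$ and $\cD(H_0(0))$, respectively. The total momentum is $P=-i\nabla_x+\Pf$. We take the following facts from \cite[Propositions 2.4 and 2.5, Theorems 2.6 and 3.12]{DH}.

\begin{prop}\label{prop:known}\leavevmode
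\begin{enumerate}[(1)]
\item As $\Lambda\to\infty$, the operators $H_\Lambda$ and $H_\Lambda(\xi)$ converge in the norm resolvent sense to selfadjoint operators $H_\infty$ and $H_\infty(\xi)$. All these operators have a lower bound $\lambda_0$ which is independent of $\Lambda$ and $\xi$.
\item For $\Lambda\le\infty$, the map $\xi\mapsto H_\Lambda(\xi)$ is norm resolvent continuous. The Lee--Low--Pines unitary transforms $H_\Lambda$ into $\int^\oplus H_\Lambda(\xi)d\xi$ and $P$ into multiplication by $\xi$.
\item For $\Lambda\le\infty$, the form domain of $H_\Lambda(\xi)$ does not depend on $\xi$. With $V_\xi=2(\xi-\Pf)$, we have the identity of forms
\begin{equation}\label{eq:shift}
H_\Lambda(\xi+k)=H_\Lambda(\xi)+k\cdot V_\xi+|k|^2 .
\end{equation}
\end{enumerate}
\end{prop}

\noindent
We write $\Sigma_\Lambda(\xi)=\inf\sigma(H_\Lambda(\xi))$ and $\Sigma^*_\Lambda=\inf_\xi\Sigma_\Lambda(\xi)$. Our first theorem is the following.

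\begin{thm}\label{thm:noev}
Assume Hypothesis~\ref{hyp1}, and let $\nu\ge1$, $\Lambda\in(0,\infty]$ and $\xi\in\R^\nu$.
\begin{enumerate}[(1)]
\item If $v/(\omega+|k|)\notin L^2(B_1)$, then $H_\Lambda(\xi)$ has no eigenvalues.
\item If $v/(\omega+|k|^2)\notin L^2(B_1)$, then $\Sigma_\Lambda(\xi)$ is not an eigenvalue of $H_\Lambda(\xi)$.
\end{enumerate}
\end{thm}

\begin{rem}
Suppose $v/\omega$ is not square-integrable on any ball around zero. Then (1) applies if $\omega(k)\ge c|k|$ near zero for some $c>0$, which is the case under Hypothesis~3 of \cite{DH}. Part (2) applies as soon as $\omega(k)\ge c|k|^2$ near zero. For $\omega=|k|$ and $\Lambda<\infty$ the condition in (1) is optimal: if it fails, then the fibers with small $|\xi|$ have a ground state, see \cite{Frohlich,HHS}.
\end{rem}

\noindent
If the coupling is at least as singular as the physical one at every small scale, we obtain a quantitative statement. Note that $\cF_0=\bigcup_{r>0}\Ran\Pi_{B_r}$ is dense in $\cF$.

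\begin{thm}\label{thm:holder}
Assume Hypothesis~\ref{hyp1} and
\begin{equation}\label{eq:lower}
\liminf_{r\to0}\,r^{-2}\int_{\{\omega(k)+|k|\le r\}}v(k)^2dk>0 ,
\end{equation}
and let $E_*\in\R$. Then there is $\alpha>0$ with the following property. For all $\Lambda\in(0,\infty]$ and $\eta\in\cF_0$, there is $C<\infty$ such that
\[
\|1_{[E-\eps,E+\eps]}(H_\Lambda(\xi))\eta\|^2\le C\eps^\alpha\qquad\text{for all }\xi\in\R^\nu,\ E\le E_*,\ \eps>0 .
\]
In particular, the spectral projections of $H_\Lambda(\xi)$ vanish on Borel sets of Hausdorff dimension zero.
\end{thm}

\noindent
For absolute continuity, we add an assumption on small boson momenta.

\begin{hyp}\label{hyp2}
We have $\nu=3$, and there are $\kappa,g_0>0$ such that $\omega(k)=|k|$ and $|v(k)|\ge g_0|k|^{-1/2}$ for $0<|k|\le\kappa$.
\end{hyp}

\begin{thm}\label{thm:ac}
Assume Hypotheses~\ref{hyp1} and~\ref{hyp2}, and let $\Lambda\in(0,\infty]$.
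\begin{enumerate}[(1)]
\item The joint spectral measure of $(H_\Lambda,P)$ is absolutely continuous with respect to Lebesgue measure on $\R^4$. For almost every $\xi\in\R^3$, the spectrum of $H_\Lambda(\xi)$ is purely absolutely continuous.
\item For every $\xi\in\R^3$, the spectrum of $H_\Lambda(\xi)$ in $[\Sigma_\Lambda^*,\Sigma_\Lambda^*+\eps_0]$ is purely absolutely continuous. Here, $\eps_0>0$ is a universal constant.
\end{enumerate}
\end{thm}

\begin{ex}
The physical model \eqref{eq:physical} satisfies Hypotheses~\ref{hyp1} and~\ref{hyp2}, and the integral in \eqref{eq:lower} equals $\pi g^2r^2/2$. Thus all three theorems apply to it, for every $g\ne0$ and with or without ultraviolet cutoff.
\end{ex}

\section{Proof of Eigenvalue Absence}\label{sec:noev}

In this section, we prove Theorems~\ref{thm:noev} and~\ref{thm:holder}. Here and below, we calculate at finite $\Lambda$ and then pass to the limit. For $\psi\in\cD(H_\infty(\xi))$, the vectors $\psi_\Lambda=(H_\Lambda(\xi)+i)^{-1}(H_\infty(\xi)+i)\psi$ satisfy
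\begin{equation}\label{eq:approx}
\psi_\Lambda\to\psi\qquad\text{and}\qquad H_\Lambda(\xi)\psi_\Lambda\to H_\infty(\xi)\psi .
\end{equation}
The same holds for the full operators.

We fix $\Lambda\in(0,\infty]$ and $\xi\in\R^\nu$. For measurable sets $T\subset S\subset B_{\min\{1,\Lambda\}}$, we write
\begin{equation}\label{eq:proj}
s=\|1_Sv\|,\quad t=\|1_Tv\|,\quad \Pi_0=\Pi_S,\quad \Pi_i=1_{\{N_S=i,\ N_T\ge1\}}\quad(i=1,2).
\end{equation}
Both theorems rest on the next estimate.

\begin{lem}\label{lem:key}
Let $E\in\R$, $b\ge\max\{1,E-\lambda_0+1\}$ and $0<r\le1/(8b)$. Assume that one of the following holds:
\begin{enumerate}[(a)]
\item $\omega(k)+|k|\le r$ on $T$;
\item $\omega(k)+|k|^2\le r$ on $T$, $T=-T$ and $E=\Sigma_\Lambda(\xi)$.
\end{enumerate}
Let $\psi\in\cD(H_\Lambda(\xi))$ be normalized, and set $\delta=\|(H_\Lambda(\xi)-E)\psi\|$ and $p_i=\|\Pi_i\psi\|$. If $\delta+s<1$, then
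\begin{equation}\label{eq:key}
(4p_0^2-1)\,t\le 9\delta+12(s+br)(p_1+p_2).
\end{equation}
\end{lem}

\begin{proof}
We may assume $t>0$. Let first $\Lambda<\infty$, and set $h=H_\Lambda(\xi)-E$ and $\psi_i=\Pi_i\psi$. The projections $\Pi_i$ preserve $\cD(h)$ and commute with $h-\ph(1_Sv)$, and $\Pi_i\ph(1_Sv)\Pi_i=0$. Let $e=1_Tv/t$ and $\phi=a^\dagger(e)\psi_0$. Then $\phi\in\cD(h)\cap\Ran\Pi_1$ and $\|\phi\|=p_0$. By counting the bosons in $S$ and $T$, we find
\begin{align*}
\Pi_0h\psi&=\Pi_0h\psi_0+\Pi_0a(1_Sv)\psi,\\
\Pi_1h\psi&=\Pi_1h\psi_1+t\phi+\Pi_1a(1_Sv)\psi_2 .
\end{align*}
With $d=\delta+\sqrt2\,sp_2$, this yields
\begin{equation}\label{eq:sectors}
\|\Pi_0h\psi_0\|\le\delta+s\qquad\text{and}\qquad\|\Pi_1h\psi_1+t\phi\|\le d .
\end{equation}
We pair the second vector with $\phi$ and with $\psi_1$ and obtain
\begin{equation}\label{eq:paired}
tp_0^2\le|\ip{\phi,h\psi_1}|+d\qquad\text{and}\qquad|\ip{\psi_1,h\psi_1}|\le p_1(t+d).
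\end{equation}
We claim that
\begin{equation}\label{eq:claim}
|\ip{\phi,h\psi_1}|\le(\delta+s+3br)p_1+\tfrac14(t+d).
\end{equation}
Together with \eqref{eq:paired}, this gives $(4p_0^2-1)t\le5d+4(\delta+s+3br)p_1$, which implies \eqref{eq:key}.

The map $\eta\mapsto(a_k\eta)_{k\in T}$ is unitary from $\Ran\Pi_1$ onto $L^2(T,\Ran\Pi_0)$, and it sends $\phi$ to $e(k)\psi_0$. For $\eta,\eta'\in\cD(h)\cap\Ran\Pi_1$, the definition of $h$ gives
\begin{equation}\label{eq:oneboson}
\ip{\eta,h\eta'}=\int_T\ip{a_k\eta,(h-k\cdot V_\xi+\omega(k)+|k|^2)a_k\eta'}\,dk .
\end{equation}
In both cases we have $\omega+|k|^2\le r$ on $T$.

In case (b), the function $e^2$ is even, so the term $k\cdot V_\xi$ drops out of $\ip{\phi,h\phi}$. Hence $\ip{\phi,h\phi}\le\delta+s+r$ by \eqref{eq:sectors}. As $h\ge0$, the Cauchy--Schwarz inequality and \eqref{eq:paired} show
\[
|\ip{\phi,h\psi_1}|\le\big((\delta+s+r)p_1(t+d)\big)^{1/2}\le(\delta+s+r)p_1+\tfrac14(t+d).
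\]
This proves \eqref{eq:claim}, and it uses no property of $b$ other than $b\ge1$.

In case (a), let $G=H_\Lambda(\xi)-\lambda_0+1$, so that $0\le G\le h+b$. For unit vectors $n$, the bound $H_\Lambda(\xi\mp n)\ge\lambda_0$ and \eqref{eq:shift} imply $\pm n\cdot V_\xi\le G$. Therefore \eqref{eq:oneboson} and \eqref{eq:sectors} give
\[
|\ip{\phi,h\psi_1}|\le(\delta+s+r)p_1+r\,\|G^{1/2}\psi_0\|\Big(\int_T\|G^{1/2}a_k\psi_1\|^2dk\Big)^{1/2}.
\]
Here, $\|G^{1/2}\psi_0\|^2\le b+\delta+s\le2b$. Since $|k|\le\frac12$ on $T$, we also have $G\le2(G-k\cdot V_\xi)$ there. By \eqref{eq:oneboson} and \eqref{eq:paired}, it follows that
\[
\int_T\|G^{1/2}a_k\psi_1\|^2dk\le2\big(\ip{\psi_1,h\psi_1}+bp_1^2\big)\le2b(p_1+t+d)^2 .
\]
Thus $|\ip{\phi,h\psi_1}|\le(\delta+s+r)p_1+2br(p_1+t+d)$, and \eqref{eq:claim} follows from $2br\le\frac14$.

For $\Lambda=\infty$, we apply \eqref{eq:key} to the normalized vectors from \eqref{eq:approx} and take the limit. In case (b), we do so with the energies $\Sigma_\Lambda(\xi)$, which converge to $\Sigma_\infty(\xi)$ by Proposition~\ref{prop:known}~(1).
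\end{proof}

\noindent
We will also need that $\Pi_S$ almost commutes with the Hamiltonian.

\begin{lem}\label{lem:comm}
Let $H=H_\Lambda(\xi)$. Then $\|[e^{iyH},\Pi_S]\|\le s|y|$ for $y\in\R$. If $\eta\in\Ran\Pi_S$, $E\in\R$, $\eps>0$ and $R=(H-E-i\eps)^{-1}$, then
\[
\|(1-\Pi_S)R\eta\|\le s\eps^{-1}\|R\eta\| .
\]
\end{lem}

\begin{proof}
For $\Lambda<\infty$, the commutator $[H,\Pi_S]=a^\dagger(1_Sv)\Pi_S-\Pi_Sa(1_Sv)$ has norm $s$. The claims follow from Duhamel's formula and from $(1-\Pi_S)R\eta=R[\Pi_S,H]R\eta$. Both are preserved in the limit $\Lambda\to\infty$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:noev}}]
Let $\psi$ be a normalized eigenvector with eigenvalue $E$. For (1), set $\varrho=\omega+|k|$. For (2), assume $E=\Sigma_\Lambda(\xi)$ and set $\varrho=\omega+|k|^2$. We have to show that $v/\varrho\in L^2(B_1)$.

Let $S_j=\{\varrho\le2^{-j}\}\subset B_{2^{-j/2}}$ and $T_j=S_j\setminus S_{j+1}$. We attach an index $j$ to the corresponding objects from \eqref{eq:proj} and Lemma~\ref{lem:key}. Then $s_j\to0$ and $p_{0,j}\to1$. For $i\in\{1,2\}$, we have
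\[
\Pi_{i,j}=1_{\{N_{S_j}=i,\ N_{S_{j+1}}<i\}} .
\]
Since $N_{S_j}$ is non-increasing in $j$, these projections are mutually orthogonal for fixed $i$. Hence, with $b=E-\lambda_0+1$, the numbers $c_j=12b(p_{1,j}+p_{2,j})$ are square-summable. For large $j$, Lemma~\ref{lem:key} applies with $\delta=0$ and $r=2^{-j}$ and yields
\begin{equation}\label{eq:scale}
t_j\le c_j(s_j+2^{-j}).
\end{equation}
Consequently,
\[
s_j^2=\sum_{l\ge j}t_l^2\le(s_j+2^{-j})^2\sum_{l\ge j}c_l^2 .
\]
For all $j$ beyond some $j_0$, the last sum is at most $\frac14$, so that $s_j\le2^{-j}$. Now \eqref{eq:scale} shows $2^jt_j\le2c_j$ for $j\ge j_0$, and therefore
\[
\int_{S_{j_0}}\frac{v^2}{\varrho^2}\,dk\le\sum_{j\ge j_0}4^{j+1}t_j^2\le16\sum_{j\ge j_0}c_j^2<\infty .
\]
Outside $S_{j_0}$ we have $\varrho>2^{-j_0}$. As $v\in L^2(B_1)$, the proof is complete.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:holder}}]
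Let $b=\max\{1,E_*-\lambda_0+1\}$, and choose $\gamma>0$ such that $\gamma^2$ is smaller than the limit inferior in \eqref{eq:lower}. Fix $\eta\in\cF_0$ and $E\le E_*$, and write $h=H_\Lambda(\xi)-E$. Lebesgue measure has no atoms. Hence, for every small $r>0$, there is a set $S\subset\{\omega+|k|\le r\}$ with $s=\gamma r$, and we have $\Pi_S\eta=\eta$. The required smallness of $r$, here and below, does not depend on $\xi$ or $E$.

Let $Q=1_{\{|h|\le s/9\}}$. We apply Lemma~\ref{lem:key}~(a) with $T=S$ to a normalized $\psi\in\Ran Q$ and find
\[
4p_0^2-2\le12(1+b/\gamma)\sqrt{2(1-p_0^2)} .
\]
This forces $p_0\le1-2c$ with a constant $c\in(0,\frac14)$ depending only on $b/\gamma$. Thus $\|Q\Pi_S\|=\|\Pi_SQ\|\le1-2c$. Now set $\eps=s/c$, which can be any sufficiently small positive number, and let $\zeta_\eps=\eps(h-i\eps)^{-1}\eta$. By Lemma~\ref{lem:comm},
\[
\|Q\zeta_\eps\|\le\|Q\Pi_S\|\,\|\zeta_\eps\|+\|(1-\Pi_S)\zeta_\eps\|\le(1-c)\|\zeta_\eps\| .
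\]
Define $\theta\in(0,1)$ by $\theta^2(1+81c^{-2})=c/2$. The function $\theta^2(y^2+\eps^2)/(y^2+\theta^2\eps^2)$ is at most $1+c^2$ for $|y|\le c\eps/9$, and at most $c/2$ for all other $y$. By the spectral theorem,
\[
\|\zeta_{\theta\eps}\|^2\le\big((1+c^2)(1-c)^2+c/2\big)\|\zeta_\eps\|^2\le(1-c/2)\|\zeta_\eps\|^2 .
\]
Since $\|\zeta_\eps\|\le\|\eta\|$ for all $\eps>0$, iteration gives $\|\zeta_\eps\|^2\le C\eps^\alpha$, where $\theta^\alpha=1-c/2$. The asserted bound follows from $\|1_{\{|h|\le\eps\}}\eta\|^2\le2\|\zeta_\eps\|^2$.

In particular, the spectral measure of $\eta$ vanishes on Borel subsets of $(-\infty,E_*]$ with zero $\alpha$-dimensional Hausdorff measure. This implies the last statement, because $E_*$ is arbitrary and $\cF_0$ is dense.
\end{proof}

\section{Proof of Absolute Continuity}\label{sec:ac}

In this section, we prove Theorem~\ref{thm:ac}. We assume Hypotheses~\ref{hyp1} and~\ref{hyp2}, fix $\Lambda\in(0,\infty]$, and decrease $\kappa$ such that $\kappa\le\min\{1,\Lambda\}$. Both parts of the proof use a bound on the field energy.

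\begin{lem}\label{lem:energy}
There is a constant $C$, independent of $\Lambda$ and $\xi$, such that
\[
\|\Hf^{1/2}\psi\|^2\le2\ip{\psi,H\psi}+C\|\psi\|^2\qquad\text{for }H\in\{H_\Lambda,H_\Lambda(\xi)\}\text{ and }\psi\in\cD(H).
\]
\end{lem}

\begin{proof}
The pair $(\omega/2,v)$ satisfies Hypothesis~\ref{hyp1}. For $\Lambda<\infty$, its Hamiltonian differs from $H-\frac12\Hf$ by the constant
\[
\int\frac{v_\Lambda^2\,\omega}{(\omega+2|k|^2)(\omega+|k|^2)}\,dk\le\int v^2\min\{\omega^{-1},\omega|k|^{-4}\}\,dk<\infty .
\]
So $H-\frac12\Hf$ is bounded below uniformly in $\Lambda$ and $\xi$, by Proposition~\ref{prop:known}~(1). The case $\Lambda=\infty$ follows from \eqref{eq:approx} and the lower semicontinuity of $\psi\mapsto\|\Hf^{1/2}\psi\|$.
\end{proof}

\subsection{The Energy-Momentum Spectrum}

Here, we write $H=H_\Lambda$. For $\Psi\in L^2(\R^3,\cF)$, we set
\[
\Psi_t=e^{it\Hf}e^{-itH}\Psi .
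\]
If $\Psi\in\cD(H)$, then $\sup_t\|\Hf^{1/2}\Psi_t\|<\infty$ by Lemma~\ref{lem:energy}. To a real function $f\in L^2(\R^3)$ supported in $B_\kappa$, we associate the bounded solution of the wave equation
\[
u_f(t,x)=2\int v(k)f(k)\sin(t|k|-k\cdot x)\,dk .
\]

\begin{lem}\label{lem:heisenberg}
Let $F\in C^\infty(\R)$ with $F$ and $F'$ bounded. For all $\Psi$ and $t$, we have
\[
\ip{\Psi_t,F(\ph(f))\Psi_t}=\ip{\Psi,F(\ph(f))\Psi}+\int_0^t\ip{\Psi_s,u_f(s,x)F'(\ph(f))\Psi_s}\,ds .
\]
\end{lem}

\begin{proof}
Let first $\Lambda<\infty$, $\Psi\in\cD(H)$ and $F(y)=e^{i\lambda y}$. Since $F(\ph(f))$ commutes with $\Delta_x$, the left hand side is unchanged if we replace $\Psi_t$ by the continuously differentiable function $e^{itH_0}e^{-itH}\Psi$. Its derivative is thus the expectation of the commutator $i[\ph(e^{it\omega-ik\cdot x}v_\Lambda),F(\ph(f))]$ in $\Psi_t$. By the Weyl relations, $e^{i\lambda\ph(f)}$ preserves $\cD(\ph(f_1))$ for every $f_1\in L^2(\R^3)$, and on this domain
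\[
i[\ph(f_1),e^{i\lambda\ph(f)}]=-2\operatorname{Im}\ip{f_1,f}\,i\lambda e^{i\lambda\ph(f)} .
\]
For $f_1=e^{it\omega-ik\cdot x}v_\Lambda$, we have $-2\operatorname{Im}\ip{f_1,f}=u_f(t,x)$. This proves the formula in the present case.

It extends to all $\Psi$ by density and to $F\in C_c^\infty(\R)$ by Fourier inversion. General $F$ are obtained by multiplying with smooth cutoffs and using bounded convergence. Finally, $u_f$ does not depend on $\Lambda\ge\kappa$, so the case $\Lambda=\infty$ follows from the strong convergence of the unitary groups.
\end{proof}

\noindent
We now construct normalized functions $f$ for which $u_f$ is non-negative and has a large time integral. This is where the infrared divergence enters.

\begin{lem}\label{lem:waves}
There are real functions $f_J$, $J\in\N$, supported in $B_\kappa$, such that the following holds.
\begin{enumerate}[(1)]
\item $\|f_J\|=1$, $\omega^{-1/2}f_J\in L^2(\R^3)$, and $f_J$ is bounded outside every neighborhood of zero.
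\item $u_{f_J}(t,x)\ge0$ for all $t\ge0$ and $x\in\R^3$.
\item For every $M>0$, we have $\displaystyle\lim_{J\to\infty}\int_1^\infty\inf_{|x|\le Mt}u_{f_J}(t,x)\,dt=\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w=w_0*w_0$, where $w_0\ge0$ is smooth, even, supported in $B_{\kappa/2}$ and normalized such that $\int w=2$. Then $\rho(x)=\int w(k)e^{ik\cdot x}dk$ is non-negative, and $\rho(x)\ge2\cos1\ge1$ for $|x|\le1$. We set
\[
w_J(k)=\sum_{j=1}^J2^jw(2^jk),\qquad\rho_J(x)=\int w_J(k)e^{ik\cdot x}dk=\sum_{j=1}^J4^{-j}\rho(2^{-j}x).
\]
Let $\tilde f_J=w_J/(2|k|v)$ on $B_\kappa\setminus\{0\}$ and $\tilde f_J=0$ elsewhere. We have $0\le w_J(k)\le C\min\{2^J,|k|^{-1}\}$, so Hypothesis~\ref{hyp2} gives
\[
|\tilde f_J(k)|^2\le C|k|^{-1}\min\{4^J,|k|^{-2}\}\qquad\text{and}\qquad\|\tilde f_J\|^2\le CJ ,
\]
with constants independent of $J$. Thus $f_J=\tilde f_J/\|\tilde f_J\|$ satisfies (1).

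Let $dn$ be the uniform probability measure on the unit sphere $\mathbb S^2$. As $w_J$ is even, we obtain Kirchhoff's formula
\[
u_{\tilde f_J}(t,x)=\int w_J(k)\frac{\sin t|k|}{|k|}e^{ik\cdot x}dk=t\int_{\mathbb S^2}\rho_J(x+tn)\,dn ,
\]
which proves (2). If $1\le R\le2^J$ and $|y|\le R$, then $\rho_J(y)\ge(2R)^{-2}$; to see this, keep only the term with the smallest $j\ge1$ such that $2^j\ge R$. Taking $R=(M+1)t$, we find
\[
\inf_{|x|\le Mt}u_{f_J}(t,x)\ge\frac{1}{4(M+1)^2\sqrt{CJ}\;t}\qquad\text{for }1\le t\le\frac{2^J}{M+1}.
\]
The integral of the right hand side over this interval grows like $\sqrt J$, which proves (3).
\end{proof}

\noindent
The only information we need on the particle is that it moves at most ballistically. Its speed may exceed that of the bosons.

\begin{lem}\label{lem:ballistic}
For normalized $\Psi\in\cD(H)$, there is $M>0$ such that $\|1_{\{|x|>Mt\}}\Psi_t\|^2\le\frac14$ for all $t\ge1$.
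\end{lem}

\begin{proof}
Let $\vartheta$ be smooth with $1_{B_{1/2}}\le\vartheta\le1_{B_1}$, and set $\vartheta_R(x)=\vartheta(x/R)$. For $\Lambda<\infty$ and $y\in\R$, we have
\[
\lambda_0\le e^{-iy\vartheta_R}He^{iy\vartheta_R}=H+y\,i[H,\vartheta_R]+y^2|\nabla\vartheta_R|^2 .
\]
The choices $y=\mp R$ give $\pm i[H,\vartheta_R]\le R^{-1}(H-\lambda_0+\|\nabla\vartheta\|_\infty^2)$. Since $\vartheta_R$ commutes with $\Hf$, integration yields
\[
\ip{\Psi_t,\vartheta_R\Psi_t}\ge\ip{\Psi,\vartheta_R\Psi}-\frac tR\big(\ip{\Psi,H\Psi}-\lambda_0+\|\nabla\vartheta\|_\infty^2\big).
\]
By \eqref{eq:approx}, this also holds for $\Lambda=\infty$. For $R=Mt$, the right hand side tends to $1$ as $M\to\infty$, uniformly in $t\ge1$.
\end{proof}

\noindent
We call $\Psi$ \emph{singular} if its spectral measure with respect to $(H,P)$ is carried by a Lebesgue null set in $\R^4$. The next lemma says that a singular vector cannot radiate two bosons into the same mode.

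\begin{lem}\label{lem:counter}
Let $\Psi\in\cD(H)$ be singular. Let $e$ be normalized, bounded and supported in $S=\{\eps\le|k|\le\kappa\}$ for some $\eps>0$. Then
\[
\liminf_{t\to\infty}\|1_{\{n(e)\ge2\}}\Psi_t\|=0 .
\]
\end{lem}

\begin{proof}
The operators $n(e)$ and $N_S$ commute, and $n(e)\le N_S$. Hence
\[
B=n(e)(n(e)-1)\max\{N_S,1\}^{-2}
\]
satisfies $0\le B\le1$ and $1_{\{n(e)\ge2\}}\le l^2B+N_S/l$ for all $l\in\N$. Since $\eps N_S\le\Hf$, the expectation of $N_S$ in $\Psi_t$ is bounded in $t$. It therefore suffices to prove $\liminf_{t\to\infty}\ip{\Psi_t,B\Psi_t}=0$.

For $z=(s,y)\in\R\times\R^3$, let $B(z)=e^{i(s\Hf-y\cdot\Pf)}Be^{-i(s\Hf-y\cdot\Pf)}$. We first show that
\begin{equation}\label{eq:smooth}
\int_{\R^4}\ip{\eta,B(z)\eta}\,dz\le C\|\eta\|^2\qquad\text{for all }\eta\in\cF .
\end{equation}
Set $\Theta(k_1,k_2)=\overline{e(k_1)e(k_2)}\,(N_S+2)^{-1}a_{k_1}a_{k_2}\eta$. Then $\int_{S\times S}\|\Theta\|^2\le\|e\|_\infty^4\|\eta\|^2$ and
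\[
\ip{\eta,B(z)\eta}=\Big\|\int_{S\times S}e^{-is(|k_1|+|k_2|)+iy\cdot(k_1+k_2)}\,\Theta(k_1,k_2)\,dk_1dk_2\Big\|^2 .
\]
Consider the map $p(k_1,k_2)=(|k_1|+|k_2|,k_1+k_2)$. At fixed $q=k_1+k_2\ne0$, we use the coordinates $r_i=|k_i|$. After integrating over the azimuthal angle, we have $dk_1=2\pi r_1r_2|q|^{-1}dr_1dr_2$ on the region $|r_1-r_2|\le|q|\le r_1+r_2$. It follows that $p$ maps Lebesgue measure on $S\times S$ to a measure on $\R^4$ with density at most $2\pi\kappa^2$. By Plancherel's theorem, $G\mapsto\widehat G\circ p$ is thus bounded from $L^2(\R^4,\cF)$ to $L^2(S\times S,\cF)$. Applying its adjoint to $\Theta$ gives \eqref{eq:smooth}. By integration over $x$, the same bound holds on $L^2(\R^3,\cF)$.

Now let $\tau_t(B)=e^{itH}e^{-it\Hf}Be^{it\Hf}e^{-itH}$. Along some sequence $T_j\to\infty$, the averages $T_j^{-1}\int_0^{T_j}\tau_t(B)dt$ converge weakly to an operator $\bar B$ with $0\le\bar B\le1$. The unitaries $U(z)=e^{i(sH-y\cdot P)}$ satisfy $U(z)\tau_t(B)U(z)^*=\tau_{t+s}(B(z))$. A fixed time shift does not affect the limit of the averages, so
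\[
\ip{U(z)^*\Psi,\bar B\,U(z)^*\Psi}=\lim_{j\to\infty}\frac1{T_j}\int_0^{T_j}\ip{\Psi_t,B(z)\Psi_t}\,dt .
\]
By Fatou's lemma and \eqref{eq:smooth}, this is integrable in $z$. By the Cauchy--Schwarz inequality, $z\mapsto\ip{\bar B\Psi,U(z)^*\Psi}$ is then square-integrable. Up to a reflection, this function is the Fourier transform of the complex measure $\ip{\bar B\Psi,1_{(\cdot)}(H,P)\Psi}$, which must hence be absolutely continuous. The measure is also carried by a null set, because $\Psi$ is singular. So it vanishes, and in particular its total mass $\ip{\Psi,\bar B\Psi}$ is zero. This proves the claim.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:ac} (1)}]
Suppose there is a non-zero singular vector. Applying a spectral projection of $H$, we obtain a normalized singular vector $\Psi\in\cD(H)$. Let $f=f_J$ be as in Lemma~\ref{lem:waves}, and let $\mu_t$ be the spectral measure of $\ph(f)$ in the vector $\Psi_t$. We claim that there is $R>0$, \emph{independent of $J$}, such that
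\begin{equation}\label{eq:tight}
\mu_t([-R,R])\ge\tfrac12\qquad\text{for all }t\ge0 .
\end{equation}
We will bound the tails of $\mu_t$ at $t=0$ and for $t\to\infty$, and then use monotonicity.

Choose $l\in\N$ with $\|1_{\{N>l\}}\Psi\|\le\frac14$, and let $R=\max\{13,8\sqrt{l+1}\}$. By \eqref{eq:standard} and Chebyshev's inequality,
\begin{equation}\label{eq:initial}
\mu_0(\R\setminus[-R,R])\le\Big(\frac14+\frac{2\sqrt{l+1}}R\Big)^2\le\frac14 .
\end{equation}
Next, we split $f=f_<+f_>$ with $f_<=1_{B_\eps}f$. By \eqref{eq:standard} and Lemma~\ref{lem:energy}, we can choose $\eps>0$, depending on $J$, such that $f_>\ne0$ and $\|\ph(f_<)\Psi_t\|\le1$ for all $t$. Let $e=f_>/\|f_>\|$. The operators $\ph(f_<)$ and $\ph(f_>)$ commute strongly, and $\|\ph(f_>)1_{\{n(e)\le1\}}\|\le3$. Therefore,
\begin{align*}
\mu_t(\R\setminus[-R,R])&\le\|1_{\{|\ph(f_<)|>R/2\}}\Psi_t\|^2+\|1_{\{|\ph(f_>)|>R/2\}}\Psi_t\|^2\\
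&\le\frac4{R^2}+\Big(\|1_{\{n(e)\ge2\}}\Psi_t\|+\frac6R\Big)^2 .
\end{align*}
Lemma~\ref{lem:counter} now yields
\begin{equation}\label{eq:final}
\liminf_{t\to\infty}\mu_t(\R\setminus[-R,R])\le40R^{-2}\le\tfrac14 .
\end{equation}
The position $x$ commutes with $\ph(f)$, and $u_f(t,x)\ge0$ for $t\ge0$. By Lemma~\ref{lem:heisenberg}, the integral $\int Fd\mu_t$ is thus non-decreasing in $t\ge0$ whenever $F$ is non-decreasing and as in that lemma. Approximating indicator functions, we see that $\mu_t((R,\infty))$ is non-decreasing and $\mu_t((-\infty,-R))$ is non-increasing. The first quantity is at most $\frac14$ by \eqref{eq:final}, and the second by \eqref{eq:initial}. This proves \eqref{eq:tight}.

Let $M$ be as in Lemma~\ref{lem:ballistic}. For $t\ge1$, the joint distribution of $x$ and $\ph(f_J)$ in $\Psi_t$ gives weight at least $\frac14$ to the event that $|x|\le Mt$ and $|\ph(f_J)|\le R$. Lemma~\ref{lem:heisenberg} with $F=\arctan$ hence implies
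\[
\pi\ge\int_1^\infty\ip{\Psi_t,u_{f_J}(t,x)(1+\ph(f_J)^2)^{-1}\Psi_t}\,dt\ge\frac1{4(1+R^2)}\int_1^\infty\inf_{|x|\le Mt}u_{f_J}(t,x)\,dt .
\]
Neither $R$ nor $M$ depends on $J$, so this contradicts Lemma~\ref{lem:waves}~(3). Thus the joint spectral measure is absolutely continuous.

It remains to pass to the fibers. For $\eta\in\cF$, let $m_{\xi,\eta}$ be the spectral measure of $H_\Lambda(\xi)$ in $\eta$. By Proposition~\ref{prop:known}~(2), the measure $e^{-|\xi|^2}m_{\xi,\eta}(dE)\,d\xi$ is the joint spectral measure of a vector, so it has a density $D(E,\xi)$. Testing with intervals with rational endpoints shows that $m_{\xi,\eta}(dE)=e^{|\xi|^2}D(E,\xi)\,dE$ for almost every $\xi$. We conclude by letting $\eta$ run through a countable dense subset of $\cF$.
\end{proof}

\subsection{All Fibers at Low Energies}

By part (1), the operator $H_\Lambda(\xi-k)$ is purely absolutely continuous for almost every $k$, whatever the value of $\xi$. We exploit this by removing one boson. For $0<r\le\kappa/2$, let $S_r=\{r\le|k|\le2r\}$. We write $A_r\psi=(a_k\psi)_{k\in S_r}$ and $v\otimes\psi=(v(k)\psi)_{k\in S_r}$, and we define
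\[
K_r=\int_{S_r}^\oplus\big(H_\Lambda(\xi-k)+|k|\big)\,dk\qquad\text{on }L^2(S_r,\cF).
\]
As $\|A_r\psi\|\le r^{-1/2}\|\Hf^{1/2}\psi\|$, the operator $A_r$ is $H_\Lambda(\xi)$-bounded by Lemma~\ref{lem:energy}.

\begin{lem}\label{lem:singularpull}
Let $\psi\in\cD(H_\Lambda(\xi))$ belong to the singular subspace of $H_\Lambda(\xi)$, and let $\Phi\in L^2(S_r,\cF)$. If
\[
G(t)=\ip{e^{-itK_r}\Phi,v\otimes e^{-itH_\Lambda(\xi)}\psi}
\]
is integrable on $(0,\infty)$, then $\ip{\Phi,A_r\psi}=i\int_0^\infty G(t)\,dt$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:pull}, we have
\[
\ip{\Phi,A_r\psi}=\ip{e^{-itK_r}\Phi,A_re^{-itH_\Lambda(\xi)}\psi}+i\int_0^tG(s)\,ds .
\]
Almost all fibers of $K_r$ are purely absolutely continuous, and hence so is $K_r$. We apply Lemma~\ref{lem:mean} to the bounded operator $A_r(H_\Lambda(\xi)+i)^{-1}$ and the vector $(H_\Lambda(\xi)+i)\psi$. It shows that the time average of the first term on the right tends to zero.
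\end{proof}

\noindent
For $\eps_0>0$, to be chosen below, let $L(\xi)=\eps_0^{-1}(H_\Lambda(\xi)-\Sigma^*_\Lambda)\ge0$. The next lemma expresses that the particle is slow at low energies.

\begin{lem}\label{lem:slow}
Let $\chi\in C_c^\infty(\R)$ and $n\in\mathbb S^2$. Then $\lambda\mapsto\chi(L(\xi-\lambda n))$ is smooth in norm. Its $j$-th derivative is bounded by $C_{\chi,j}\,\eps_0^{-j/2}$, where $C_{\chi,j}$ depends only on $\chi$ and $j$.
\end{lem}

\begin{proof}
By \eqref{eq:shift}, we have $L(\xi-\sqrt{\eps_0}\,yn)=L(\xi)+yD+y^2$ with the form $D=-\eps_0^{-1/2}n\cdot V_\xi$. Non-negativity at $y=\pm1$ shows $\pm D\le L(\xi)+1$. Hence $R(y)=(L(\xi-\sqrt{\eps_0}\,yn)+1)^{-1}$ satisfies
\[
R(y)=R(0)^{1/2}\big(1+y\tilde D+y^2R(0)\big)^{-1}R(0)^{1/2}\qquad\text{for }|y|\le\tfrac12,
\]
with $\|\tilde D\|\le1$. By the Neumann series, each derivative of $R$ at $y=0$ has a universal bound. Since $\xi$ is arbitrary, the same bound holds at every $y$. Choose $\tilde\chi\in C_c^\infty(\R)$ with $\tilde\chi(1/(1+x))=\chi(x)$ for $x\ge0$. We write $\tilde\chi(R(y))$ as a Fourier integral over $e^{isR(y)}$. By Duhamel's formula, the $j$-th derivative of $e^{isR(y)}$ in $y$ is bounded by $C_j(1+|s|)^j$, and the claim follows.
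\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:ac} (2)}]
We fix three real functions once and for all. Let $\chi\in C_c^\infty(\R)$ with $1_{[0,1]}\le\chi\le1$. Let $\chi_1\in C_c^\infty(\R)$ with $\chi_1(y)=y$ on the support of $\chi$. Let $0\le w\in C_c^\infty((1,2))$ with $\int w(\lambda)\lambda^{-1}d\lambda=1$. We set
\[
X_n(\lambda)=\chi(L(\xi-\lambda n))\qquad\text{and}\qquad Y_n(\lambda)=\eps_0\,\chi_1(L(\xi-\lambda n)).
\]
By Lemma~\ref{lem:slow}, we have $\|Y_n'\|\le c:=C_{\chi_1,1}\sqrt{\eps_0}$. We require $c\le\frac12$.

Suppose $\psi=1_{[0,1]}(L(\xi))\psi$ is a normalized vector in the singular subspace of $H_\Lambda(\xi)$. We apply Lemma~\ref{lem:singularpull} to
\[
\Phi_r(k)=e_r(k)\,X_{k/|k|}(|k|)\,\psi_r,\qquad\text{where}\quad e_r(k)=\frac{w(|k|/r)}{4\pi|k|^2v(k)},\quad\psi_r=\Pi_{B_{2r}}\psi ,
\]
and $e_r=0$ outside $S_r$. By Hypothesis~\ref{hyp2}, the norm $\|e_r\|$ is bounded as $r\to0$. Further, $\psi_r\to\psi$.

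We first show that
\begin{equation}\label{eq:lhs}
\lim_{r\to0}\ip{\Phi_r,A_r\psi}=0 .
\end{equation}
We have $\|1_{B_{2r}}v\|^2\le2r\|1_{B_{2r}}\omega^{-1/2}v\|^2=o(r)$. Lemma~\ref{lem:comm} and Fourier inversion thus give $\|[\chi(L(\xi)),\Pi_{B_{2r}}]\|=o(r^{1/2})$. Together with $\chi(L(\xi))\psi=\psi$ and Lemma~\ref{lem:slow}, this shows $\|X_{k/|k|}(|k|)\psi_r-\psi_r\|=o(r^{1/2})$ uniformly in $k\in S_r$. Since $\|A_r\psi\|=O(r^{-1/2})$, we obtain
\[
\ip{\Phi_r,A_r\psi}=\ip{a^\dagger(e_r)\psi_r,\psi}+o(1).
\]
The vector $a^\dagger(e_r)\psi_r$ is orthogonal to $\psi_r$ and has norm at most $\|e_r\|$. So the first term on the right is bounded by $\|e_r\|\,\|\psi-\psi_r\|$, and \eqref{eq:lhs} follows.

Now let $G_r$ be the function from Lemma~\ref{lem:singularpull} belonging to $\Phi_r$, and set $\Gamma_r(s)=r^{-1}G_r(s/r)$. On the range of $X_n(\lambda)$, the operators $H_\Lambda(\xi-\lambda n)-\Sigma_\Lambda^*$ and $Y_n(\lambda)$ coincide. In polar coordinates, we hence find
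\[
\Gamma_r(s)=\int_{\mathbb S^2}\int_1^2w(\lambda)\ip{\psi_r,X_n(r\lambda)\,e^{is(\lambda+Y_n(r\lambda)/r)}\,e^{-isY_n(0)/r}\psi}\,d\lambda\,dn .
\]
We compare this with $\Gamma(s)=\int w(\lambda)e^{is\lambda}d\lambda$, which satisfies $\int_0^\infty\Gamma(s)ds=i$.

For large $s$, we use Lemma~\ref{lem:phase} with $Z(\lambda)=\lambda+Y_n(r\lambda)/r$ and $W(\lambda)=w(\lambda)X_n(r\lambda)$. We have $Z'\ge1-c\ge\frac12$. If $r$ is small, depending on $\eps_0$, then Lemma~\ref{lem:slow} shows that $\|Z'''\|\le1$ and that $W$ and its first three derivatives have universal bounds. So there is a universal constant $C_1\ge1$ such that
\[
|\Gamma_r(s)|\le C_1s^{-2}\quad\text{and}\quad|\Gamma(s)|\le C_1s^{-2}\qquad\text{for }s\ge1\text{ and small }r.
\]
In particular, $G_r$ is integrable. For bounded $s$, we use Duhamel's formula, which gives
\[
\|e^{isY_n(r\lambda)/r}e^{-isY_n(0)/r}-1\|\le2cs\qquad\text{for }\lambda\in[1,2].
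\]
Since $X_n(r\lambda)\psi\to\psi$ and $\int w\le2$, it follows that $|\Gamma_r(s)-\Gamma(s)|\le4cs+o(1)$ as $r\to0$, uniformly in $s\ge0$. We split the integral at $s_0=8C_1$ and arrive at
\[
\limsup_{r\to0}\Big|\int_0^\infty G_r(t)\,dt-i\Big|\le2cs_0^2+\frac{2C_1}{s_0}=2cs_0^2+\frac14 .
\]
We now fix the universal constant $\eps_0$ so small that $2cs_0^2\le\frac14$. Then Lemma~\ref{lem:singularpull} yields $\liminf_{r\to0}|\ip{\Phi_r,A_r\psi}|\ge\frac12$. This contradicts \eqref{eq:lhs}, so no such vector $\psi$ exists.
\end{proof}

\appendix

\section{Two Lemmas from General Operator Theory}

This appendix contains the abstract facts used for Theorem~\ref{thm:ac}~(2). All Hilbert spaces are separable. The first lemma is standard.

\begin{lem}\label{lem:mean}
Let $H$ and $K$ be selfadjoint operators on Hilbert spaces $\mathfrak H$ and $\mathfrak K$, and let $A:\mathfrak H\to\mathfrak K$ be bounded. Assume that $K$ is purely absolutely continuous and that $\psi$ lies in the singular subspace of $H$. Then $T^{-1}\int_0^Te^{itK}Ae^{-itH}\psi\,dt$ converges weakly to zero as $T\to\infty$.
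\end{lem}

\begin{proof}
Every weak limit point $\bar A$ of the bounded family $T^{-1}\int_0^Te^{itK}Ae^{-itH}dt$ satisfies $e^{isK}\bar A=\bar Ae^{isH}$ for all $s$. Hence $1_M(K)\bar A=\bar A1_M(H)$ for all Borel sets $M$. Choosing a null set $M$ with $1_M(H)\psi=\psi$, we get $\bar A\psi=0$.
\end{proof}

\noindent
The second lemma is a non-stationary phase estimate for operator-valued phases. Its proof uses the familiar device of almost analytic extensions.

\begin{lem}\label{lem:phase}
Let $Z$ and $W$ be $C^3$-functions on $[1,2]$ with values in the bounded operators on a Hilbert space. Assume that $W$ has compact support in $(1,2)$, and that $Z$ is selfadjoint with $Z'\ge\frac12$ and $\|Z'''\|\le1$. Then, with a universal constant $C$,
\[
\Big\|\int_1^2W(\lambda)e^{isZ(\lambda)}d\lambda\Big\|\le Cs^{-2}\max_{0\le j\le3}\|W^{(j)}\|_\infty\qquad\text{for }s\ge1 .
\]
\end{lem}

\begin{proof}
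We may assume that the maximum equals $1$. For $y\ge0$, let $\tilde Z=Z+iyZ'-\frac12y^2Z''$, and define $\tilde W$ in the same way. With $\partial=\partial_y-i\partial_\lambda$, we have $\partial\tilde Z=\frac i2y^2Z'''$ and $\partial\tilde W=\frac i2y^2W'''$. Since $\operatorname{Re}(i\tilde Z)=-yZ'\le-y/2$, we have $\|e^{is\tilde Z}\|\le e^{-sy/2}$ for all $s\ge0$. Duhamel's formula then gives $\|\partial e^{is\tilde Z}\|\le\frac12sy^2e^{-sy/2}$. The function $I(y)=\int_1^2\tilde We^{is\tilde Z}d\lambda$ tends to zero as $y\to\infty$. As $W$ has compact support, we obtain
\[
\|I'(y)\|=\Big\|\int_1^2\partial\big(\tilde We^{is\tilde Z}\big)\,d\lambda\Big\|\le\tfrac12y^2\big(1+s(1+y)^2\big)e^{-sy/2}.
\]
Integration over $y\in(0,\infty)$ yields $\|I(0)\|\le Cs^{-2}$ for $s\ge1$.
\end{proof}

\section{Proof of a Time-Dependent Pull-Through Formula}

We verify that the usual pull-through formula, in its integrated form, survives the removal of the ultraviolet cutoff. We keep the assumptions and the notation of Section~\ref{sec:ac}.

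\begin{lem}\label{lem:pull}
Let $H=H_\Lambda(\xi)$, $K=K_r$ and $A=A_r$. For all $\psi\in\cD(H)$, $\Phi\in L^2(S_r,\cF)$ and $t\in\R$, we have
\[
\ip{e^{-itK}\Phi,Ae^{-itH}\psi}=\ip{\Phi,A\psi}-i\int_0^t\ip{e^{-isK}\Phi,v\otimes e^{-isH}\psi}\,ds .
\]
\end{lem}

\begin{proof}
Let $\Lambda<\infty$. The vectors with finitely many bosons and compact support in all momentum variables form cores for $H$ and $K$. For $\psi$ and $\Phi$ in these cores, the canonical commutation relations give $a_kH\psi=(H_\Lambda(\xi-k)+|k|)a_k\psi+v(k)\psi$ for almost every $k\in S_r$, and therefore
\[
\ip{K\Phi,A\psi}=\ip{A^*\Phi,H\psi}-\ip{\Phi,v\otimes\psi}.
\]
As $A$ is $H$-bounded, this extends to $\psi\in\cD(H)$. For $\psi\in\cD(H^2)$, the first term on the right equals $\ip{\Phi,AH\psi}$, and in this form the identity extends to $\Phi\in\cD(K)$. For such $\psi$ and $\Phi$, the asserted formula follows by differentiating its left hand side. By density, it holds for all $\psi\in\cD(H)$ and all $\Phi$.

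For $\Lambda=\infty$, we use the formula at finite cutoff with the vectors $\psi_\Lambda$ from \eqref{eq:approx}. Both unitary groups converge strongly as $\Lambda\to\infty$. By Lemma~\ref{lem:energy}, the vectors $Ae^{-itH_\Lambda(\xi)}\psi_\Lambda$ are bounded as $\Lambda\to\infty$. Since $A$ is closed, they converge weakly to $Ae^{-itH_\infty(\xi)}\psi$ for every $t$. Hence we can pass to the limit in each term.
\end{proof}

\end{document}
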